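# Frobenius semisimplicity for weight two Hilbert modular forms and rank two local systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Galois representations of Hilbert modular forms of parallel weight two are Frobenius-semisimple at every finite place, including the places above the coefficient prime. No abelian variety is assumed to be attached to the form. We deduce the Grothendieck–Serre semisimplicity conjecture for Hilbert modular and quaternionic Shimura varieties, and the Coleman–Edixhoven theorem over every totally real field. We also prove that every Frobenius element acts semisimply on every irreducible rank two ℓ-adic local system on a smooth variety over a finite field.

## 1. Introduction

The Grothendieck–Serre conjecture predicts that Frobenius acts semisimply on the cohomology of a smooth projective variety over a finite field. The same is expected for automorphic Galois representations. In rank two, the problem is to show that a Frobenius element with a repeated eigenvalue is scalar.

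### Previous results

Let $F$ be totally real, and let $\pi$ be a cuspidal automorphic representation of $\mathrm{GL}_2(\mathbb A_F)$ of parallel weight two. Let $\rho_{\pi,\ell}:\mathrm{Gal}_F\to \mathrm{GL}_2(\overline{\mathbb Q}_\ell)$ be its Galois representation, in the cohomological normalization. It is irreducible, and de Rham above $\ell$. Local–global compatibility is known at all finite places *after Frobenius semisimplification*, by work of Carayol, Taylor, Blasius–Rogawski, Saito, Kisin, Liu and Skinner; see [Ca, Ta, Sk].

Semisimplicity itself is known when $\pi$ has CM. It is also known when $\rho_{\pi,\ell}$ comes from an abelian variety, by Tate [T]. Shimura curves supply such a variety if $[F:\mathbb Q]$ is odd or $\pi$ is a discrete series at some finite place. In general its existence is open, already for level one forms over real quadratic fields. Blasius [B1] constructs it for rational eigenforms assuming Deligne's conjecture on absolute Hodge classes.

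For $F=\mathbb Q$, Coleman and Edixhoven [CE] used the abelian variety to prove that the Hecke polynomial has distinct roots. Chiriac [Ch] proved this for CM Hilbert forms of parallel weight two at places of degree one. Nekovář [Ne] proved that the *global* Galois action on the cohomology of quaternionic Shimura varieties is semisimple. This does not imply semisimplicity of individual Frobenius elements.

On a curve over a finite field, an irreducible rank two local system with infinite monodromy at a puncture comes, up to twist, from an abelian scheme, by work of Drinfeld. Without that hypothesis, for instance on a projective curve, this is a conjecture of Krishnamoorthy–Pál [KP].

### New results

**Theorem A.** *For every $F$ and $\pi$ as above, every prime $\ell$ and every finite place $v$ of $F$, including $v\mid\ell$, the Weil–Deligne representation of $\rho_{\pi,\ell}$ at $v$ is Frobenius-semisimple. Thus local–global compatibility holds without semisimplification.*

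**Corollary B.** *Suppose $F_v=\mathbb Q_p$. If $\pi_v$ is unramified, its two Satake parameters are distinct, and $|a_v(\pi)|<2\sqrt p$. If $v\mid\mathfrak n$ and $v^3\nmid\mathfrak n$, then $U_v$ is semisimple on the parallel weight two cusp forms of level $\Gamma_1(\mathfrak n)$.*

**Corollary C.** *Let $X$ be a compact quaternionic Shimura variety, or a smooth projective toroidal compactification of a Hilbert modular variety with simple normal crossings boundary, at neat level. Then every $H^i(X_{\overline{\mathbb Q}},\overline{\mathbb Q}_\ell)$ is Frobenius-semisimple at every finite place of a number field of definition. In particular, Frobenius is semisimple on the ℓ-adic and crystalline cohomology of every smooth proper reduction of $X$.*

**Theorem D.** *Let $\sigma$ be an irreducible lisse $\overline{\mathbb Q}_\ell$-sheaf of rank two on a smooth connected variety over a finite field of characteristic different from $\ell$. Then $\sigma(\mathrm{Frob}_x)$ is semisimple for every closed point $x$.*

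The new cases of Corollary C are those of even degree fields and quaternion algebras split at all finite places. They include Hilbert modular surfaces. We make no claim about higher weights.

### Method

The starting point is an idea of Lodh [Lo]. On the transcendental cohomology of a modular surface, the congruence relation identifies $\varphi+\varphi^{-1}$, for normalized Frobenius $\varphi$, with a Hecke operator. This sum therefore inherits properties from characteristic zero. Lodh uses that it preserves the Hodge filtration, and proves cases of Tate's conjecture *assuming* partial semisimplicity.

We use instead that the Hecke operator is semisimple. This bounds the Jordan blocks of Frobenius by two. We then place $\mathrm{Sym}^2\rho_{\pi,\ell}$ in the cohomology of a surface to which the bound applies. A failure of Theorem A would produce a block of size three.

Theorem D uses the divisor classes on a surface of shtukas. A related use of the Hodge index theorem, for supersingular curves on Hilbert modular surfaces, appears in the introduction of Tian–Xiao [TX].

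## 2. Jordan blocks

Let $L/\mathbb Q_p$ be finite, and let $V$ be a $\overline{\mathbb Q}_\ell$-representation of $\mathrm{Gal}_L$, de Rham if $\ell=p$. Write $(r,N)$ for its Weil–Deligne representation. Let $j(V)$ be the largest size of a Jordan block of $r(\Phi)$, for a Frobenius lift $\Phi$.

Inertia has finite image under $r$, and taking powers does not change the Jordan block sizes of an invertible matrix in characteristic zero. So $j(V)$ is independent of $\Phi$ and unchanged by finite extension of $L$. The Weil–Deligne functor is exact and compatible with tensor products. Hence:

* $j$ does not increase on passing to subquotients;
* the condition $j=1$ is preserved by direct sums and tensor products;
* if $\dim V=2$ and $j(V)=2$, then $j(\mathrm{Sym}^2V)=3$.

Suppose $V$ is a cohomology group of a variety with smooth proper reduction over $\mathbb F_q$. Then $j(V)$ is computed by the $q$-Frobenius on the special fibre, in ℓ-adic cohomology if $\ell\ne p$ and in crystalline cohomology if $\ell=p$.

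Now let $X$ be the base change to $\bar k$ of a smooth projective surface over $k=\mathbb F_q$, possibly disconnected. Let $H$ be its second ℓ-adic or crystalline cohomology, with scalars extended to an algebraically closed field. Let $\mathrm{Fr}$ be the $q$-Frobenius endomorphism of $X$, put $\phi=\mathrm{Fr}^*$, and let $\mathcal N\subset H$ be the span of the divisor classes.

**Proposition 1.** *Suppose there are a finite order automorphism $R$ of $X$, defined over $k$, and a semisimple endomorphism $T$ of $H$ such that*
$$(T-\phi-q^2R^*\phi^{-1})H\subset\mathcal N.\tag{1}$$
*Then every Jordan block of $\phi$ has size at most two.*

*Proof.* By Matsusaka's theorem, numerical and algebraic equivalence of divisors agree up to torsion. So the cup product is nondegenerate on $\mathcal N$, and $H=\mathcal N\oplus\mathcal N^\perp$. Both summands are $\phi$-stable, since $\phi$ multiplies the cup product by $q^2$.

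A power of $\phi/q$ is the identity on $\mathcal N$, so $\phi$ is semisimple there.

By (1), $T$ preserves $\mathcal N$ and acts on $H/\mathcal N\cong\mathcal N^\perp$ as $\phi+q^2R^*\phi^{-1}$. On this quotient $T$, $R^*$ and $\phi$ therefore commute, and the first two are semisimple. On a joint eigenspace with $T=t$ and $R^*=\epsilon$, we have $\phi^2-t\phi+q^2\epsilon=0$. ∎

## 3. A Shimura surface with good reduction

In §§3–4 we assume $d=[F:\mathbb Q]\ge2$ and fix a place $v\mid p$ of $F$. We allow $p=2$ and arbitrary ramification. The moduli problem is modelled on [HT, III.4].

### 3.1. The data

Fix $F\subset\overline{\mathbb Q}\subset\mathbb C$ and an $F$-embedding $\iota:\overline{\mathbb Q}\to\overline{F}_v$. Choose a totally real quadratic extension $K/F$ in which $v$ is inert, and let $w$ be the place above $v$. Write $O=O_{F_v}$ and $O'=O_{K_w}$. Let $\varpi$ be a uniformizer of $O$, and let $k=\mathbb F_q$, $q=p^f$, be its residue field.

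Choose an imaginary quadratic field $E_0$ in which $p=u\bar u$ splits, with $u$ induced by $\iota$. Put $E=KE_0$.

Let $\tau_1,\tau_2$ be the real embeddings of $K$ extending the given embedding of $F$. Let $B/K$ be the quaternion algebra ramified exactly at the other $2d-2$ real places. The field $E$ splits $B$, so it embeds in $B$.

View $W=B$ as a left $E$-vector space, with the hermitian form $h$ given by the reduced norm. It has signature $(1,1)$ at $\tau_1,\tau_2$ and is positive definite elsewhere. The action $x\mapsto xb^{-1}$ identifies the norm one group $B^1$ with $\mathrm{SU}(W,h)$.

Put $\psi=\mathrm{Tr}_{E/\mathbb Q}(\delta h)$, with $0\ne\delta\in E_0$ purely imaginary. Let $\mathbf G$ be the group of $E$-linear similitudes of $\psi$. The $E$-linear complex structures on $W_{\mathbb R}$ polarized by $\psi$ form a product of two discs $\mathcal D$. As a $B^1(K\otimes\mathbb R)$-space, $\mathcal D$ is a component of $(\mathbb C\smallsetminus\mathbb R)^2$. Choose the sign of $\delta$ so that, for these complex structures, the subspace where $E_0$ acts by its given embedding has dimension two. Then $K$ acts on this subspace by $\tau_1\oplus\tau_2$.

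Write $W\otimes\mathbb Q_p=W_u\oplus W_{\bar u}$ and $W_u=\bigoplus_{w'\mid p}W_{w'}$, where $w'$ runs over places of $K$. Then
$$\mathbf G(\mathbb Q_p)=\mathbb Q_p^\times\times\prod_{w'}\mathrm{GL}(W_{w'}).$$
Choose any lattices $\Lambda_{w'}\subset W_{w'}$, any $n\geq1$, and a sufficiently small neat level $U^p$. Set
$$U=U^p\times\mathbb Z_p^\times\times\mathrm{GL}(\Lambda_w)\times\prod_{w'\ne w}(1+p^n\mathrm{End}\,\Lambda_{w'}).$$

### 3.2. The moduli scheme

Over a locally noetherian $O$-scheme $Z$, consider abelian schemes $A$ of dimension $4d$, up to prime-to-$p$ isogeny, with the following structure.

* An action of $O_E\otimes\mathbb Z_{(p)}$.
* A prime-to-$p$ polarization $\lambda$, up to positive $\mathbb Z_{(p)}^\times$-multiples, inducing complex conjugation on $E$.
* A $U^p$-level structure, as in [Ko, §5].

Let $\mathrm{Lie}(A)^+$ be the summand on which $O_{E_0}$ acts through $\iota$. We require:

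> **(L)** $O_K\otimes\mathbb Z_p$ acts on $\mathrm{Lie}(A)^+$ through $O'$, the subring $O$ acts through the structure map, and $\mathrm{Lie}(A)^+$ is an invertible $O'\otimes_O\mathcal O_Z$-module.

Write $A[u^\infty]=\prod_{w'}G_{w'}$ and $G=G_w$. By (L), the factors with $w'\ne w$ are étale. For these we include trivializations $\Lambda_{w'}/p^n\cong G_{w'}[p^n]$ in the data. The group $G[\varpi]$ has order $q^4$, and in characteristic $p$ the group $G$ has dimension two.

Condition (L) is locally closed. So the standard construction [Ko, §5; HT, III.4] represents this functor by a quasi-projective $O$-scheme $S$. Its generic fibre descends to the corresponding smooth PEL moduli scheme $M$ over $FE_0$.

By complex uniformization [Ko, §8], $M(\mathbb C)$ is a finite union of quotients of $\mathcal D$ by torsion-free arithmetic groups. One component is
$$M_0(\mathbb C)=(\mathbf G(\mathbb Q)\cap U)\backslash\mathcal D=(B^1\cap U)\backslash\mathcal D.\tag{2}$$
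For the second equality, note that an element of $\mathbf G(\mathbb Q)\cap U$ has multiplier $\pm1$. Its determinant is a unit of $E$ all of whose absolute values are one, hence a root of unity. By neatness both equal $1$.

**Lemma 2.** *The scheme $S$ is smooth and projective over $O$, of relative dimension two.*

*Proof.* The polarization identifies $A[\bar u^\infty]$ with the dual of $A[u^\infty]$, and étale groups deform uniquely. By Serre–Tate, deforming a point of $S(\bar k)$ is therefore the same as deforming $G$ with its $O'$-action, subject to (L).

Let $\mathbb D$ denote the covariant Dieudonné crystal. Let $\mathcal R'\to\mathcal R$ be a square-zero extension of Artinian local $O$-algebras with residue field $\bar k$, and take a point over $\mathcal R$. The module $\mathbb D(G)(\mathcal R')$ is free of rank two over $O'\otimes_{\mathbb Z_p}\mathcal R'$. This holds for the Dieudonné module of the closed fibre, and follows in general by Nakayama's lemma.

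By Grothendieck–Messing, lifts satisfying (L) correspond to lifts of $\mathrm{Lie}\,G$ to an invertible quotient of
$$\overline{\mathbb D}=\mathbb D(G)(\mathcal R')\otimes_{O\otimes_{\mathbb Z_p}\mathcal R'}\mathcal R'=\overline{\mathbb D}_1\oplus\overline{\mathbb D}_2 .$$
This module is free of rank two over $O'\otimes_O\mathcal R'=\mathcal R'\times\mathcal R'$. So the deformation problem is that of a point of $\mathbb P^1\times\mathbb P^1$. This proves smoothness.

For properness, take a point over the fraction field of a discrete valuation ring over $O$. After a finite extension, $A$ has semistable reduction. The $+$-part of the Lie algebra of its semiabelian model has rank two. If the toric part of the reduction were nonzero, its rational cocharacter group would be a nonzero $E$-vector space. The $+$-part of the Lie algebra of the torus would then have dimension at least $[E:E_0]=2d>2$, which is impossible. So $A$ has good reduction, and the additional structures extend. ∎

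### 3.3. The ordinary locus

Put $X=S_{\bar k}$, and let $\mathrm F_q:G\to G^{(q)}$ be relative Frobenius. Its kernel has order $q^2$. Call a point of $X$ *ordinary* if $G$ has a nonzero étale quotient there. This condition is invariant under isogeny.

**Lemma 3.** *We have $G[\mathrm F_q]\subset G[\varpi]$. At an ordinary point, $G[\mathrm F_q]$ is the identity component of $G[\varpi]$. The nonordinary locus $D\subset X$ is closed of dimension at most one.*

*Proof.* Suppose $\varpi=g\circ\mathrm F_{p^i}$, with $0\le i<f$ and $g:G^{(p^i)}\to G$. We claim that $\mathrm{Lie}(g)=0$. For $i=0$ this follows from (L). For $0<i<f$, an element $a\in O$ acts on the source by $\bar a^{p^i}$ and on the target by $\bar a$, and these differ for some $a$. This proves the claim, so $g$ factors through one more Frobenius. By induction,
$$\varpi=\mathrm{Ver}\circ\mathrm F_q$$
for an $O'$-linear isogeny $\mathrm{Ver}:G^{(q)}\to G$ of degree $q^2$.

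At an ordinary point, the étale quotient of $G[\varpi]$ is a nonzero $O'/\varpi$-vector space, so it has order at least $q^2$. This gives the second assertion. It also shows that a point is ordinary exactly when $\mathrm{Ver}$ is étale there.

Under $O'\otimes_O\bar k=\bar k\times\bar k$, the map $\mathrm{Lie}(\mathrm{Ver})$ is a pair $(h_1,h_2)$ of maps of line bundles. It remains to show that neither $h_i$ vanishes identically near a closed point $x$.

Decompose the Dieudonné module of $G_x$ as $\bigoplus_\kappa\mathbb D_\kappa$, over the $2f$ embeddings $\kappa:O'/\varpi\to\bar k$. Each summand is free of rank two over a discrete valuation ring with uniformizer $\varpi$. The field $O'/\varpi$ acts on $\mathrm{Lie}\,G_x$ by two characters $\kappa_1$ and $\kappa_2=\kappa_1^q$, and $\overline{\mathbb D}_i=\mathbb D_{\kappa_i}/\varpi$.

On the $\kappa$-summand, the cokernel of $\mathrm F_q$ has length
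$$\sum_{m=1}^f\dim\mathrm{Lie}(G_x^{(p^m)})_\kappa=1,$$
because the characters $\kappa_i^{p^m}$ run through every embedding once. The cokernel of $\varpi$ has length two, so that of $\mathrm{Ver}$ has length one. Hence the image of $\mathrm{Ver}$ in $\overline{\mathbb D}_i$ is a line $I_i$.

For a deformation over $\bar k[\varepsilon]$, functoriality of the crystal identifies the image of $\mathrm{Ver}$ with $I_i\otimes\bar k[\varepsilon]$. So $h_i$ vanishes on the deformation exactly when this line is the kernel of the map to $(\mathrm{Lie}\,G)_i$. By the proof of Lemma 2, that kernel can be lifted arbitrarily. Thus $h_i\ne0$ on some first-order deformation of $x$. ∎

## 4. The congruence relation modulo divisors

Congruence relations on ordinary loci are classical at unramified primes; see [Mo]. We give a direct argument valid at every $v$.

### 4.1. Hecke operators

Let $C\subset G[\varpi]$ be an $O'$-stable finite locally free subgroup, and let $m\ge1$. Let $C^\perp\subset A[\bar u^m]$ be its annihilator under the Weil pairing on $A[p^m]$. Put
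$$A/_mC=A/(C\times C^\perp).$$
The kernel is maximal isotropic in $A[p^m]$, so $p^m\lambda$ descends to a prime-to-$p$ polarization. The level structures are transported by the isogeny. The construction commutes with base change.

If the base is flat over $O$, the quotient satisfies (L), since (L) can then be checked after inverting $p$. In characteristic $p$ we have
$$A/_fG[\mathrm F_q]=A^{(q)}=\mathrm{Fr}(A),\tag{3}$$
because $\ker(A\to A^{(q)})$ is maximal isotropic in $A[q]$ and has $u$-part $G[\mathrm F_q]$.

Define $R:S\to S$ by $R(A)=A/_{2f}G[\varpi]$. On the generic fibre, $R$ is Hecke translation by a central element of $\mathbf G(\mathbb Q_p)$. It has finite order there, by finiteness of class numbers of tori. By flatness, $R$ is an automorphism of $S$ of finite order.

Let $Y\to M$ classify the $O'/\varpi$-lines $C\subset G[\varpi]$. Define
$$p_1(A,C)=A,\qquad p_2(A,C)=A/_fC,\qquad \theta(A,C)=(A/_fC,\;G[\varpi]/C).$$
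Composing the two isogenies gives
$$(A/_fC)/_f(G[\varpi]/C)=R(A).\tag{4}$$
Thus $p_1\theta=p_2$ and $p_2\theta=Rp_1$. The map $\theta^2$ covers $R$ and sends $C$ to $\varpi^{-1}C/G[\varpi]$, so it is bijective on the fibres of $p_1$. Hence $\theta$ is an automorphism, and both $p_i$ are finite étale of degree $q^2+1$.

**Lemma 4.** *The operator $T=p_{1*}p_2^*$ is semisimple on the Betti, étale and de Rham cohomology of $M$.*

*Proof.* The maps $p_1,p_2,R$ are local isometries for the Bergman metric of $\mathcal D$. On harmonic forms, $R^*$ is therefore unitary, and the adjoint of $T$ is $T^\dagger=p_{2*}p_1^*$. Moreover,
$$T=(p_1\theta)_*(p_2\theta)^*=T^\dagger R^*.$$
Taking adjoints gives $T^\dagger=(R^*)^{-1}T$, so $TT^\dagger=T^\dagger T$. Thus $T$ is normal, hence semisimple. The comparison isomorphisms give the other cases. ∎

### 4.2. Reduction of the correspondence

**Theorem 5.** *For every $\ell$, including $\ell=p$, we have $j\big(H^2(M_{\overline F_v},\overline{\mathbb Q}_\ell)\big)\le2$.*

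*Proof.* Take the closure of the cycle $(p_1,p_2)_*[Y]$ in $S\times_OS$, and let $\mathcal Z$ be its geometric special fibre. This is an effective two-dimensional cycle on $X\times X$. Specialization commutes with proper pushforward [Fu, §20.3], so both projections send $\mathcal Z$ to $(q^2+1)[X]$.

*The support.* Every closed point $(x,y)$ of the support is the reduction of the image of some $(A,C)\in Y(L)$, with $L/F_v$ finite. By properness, $A$ extends over $O_L$, and $C$ extends by schematic closure. Hence $y=x/_f\overline C$ for an $O'$-stable subgroup $\overline C\subset G_x[\varpi]$ of order $q^2$.

If $x$ is nonordinary, so is $y$. If $x$ is ordinary, Lemma 3 leaves two cases.

* $\overline C$ is connected. Then $\overline C=G_x[\mathrm F_q]$, and $y=\mathrm{Fr}(x)$ by (3).
* $\overline C(\bar k)\ne0$. This group is an $O'/\varpi$-vector space, so $\overline C$ is étale. Then $G_x[\varpi]/\overline C$ is connected and equals $G_y[\mathrm F_q]$. By (3) and (4), $\mathrm{Fr}(y)=R(x)$.

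So $\mathcal Z$ is supported on $\Gamma\cup\Gamma'\cup(D\times D)$, where
$$\Gamma=\{(x,\mathrm{Fr}\,x)\},\qquad\Gamma'=\{(R^{-1}\mathrm{Fr}\,y,\;y)\}.$$

*The multiplicities.* Over a connected component of the first factor, $\Gamma$ and $\Gamma'$ each have one irreducible component. Their degrees under the two projections are $(1,q^2)$ and $(q^2,1)$ respectively. Let $a,b\ge0$ be their multiplicities in $\mathcal Z$. Since $\dim D\le1$, the first projection gives $a+q^2b=q^2+1$. The second gives $q^2a\le q^2+1$. Hence $a=b=1$, and
$$\mathcal Z=\Gamma+\Gamma'+\sum_i n_i\,[C_i\times C_i']$$
for certain curves $C_i,C_i'\subset D$.

*The action on cohomology.* Identify $H$ with the étale or de Rham cohomology of the generic fibre, using smooth proper base change or the Berthelot–Ogus isomorphism [BO]. These identifications are compatible with specialization of cycle classes; see [GM] for the crystalline case. So $\mathcal Z$ acts as $T$, which is semisimple by Lemma 4.

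The graph $\Gamma$ acts as $\phi$. The transposed graph $\Gamma'$ acts as $(R^{-1}\mathrm{Fr})_*=q^2R^*\phi^{-1}$. The cycle $C_i\times C_i'$ acts by $\xi\mapsto(\xi\cdot C_i')[C_i]$, which has image in $\mathcal N$. Thus (1) holds, and Proposition 1 applies. ∎

## 5. Proof of Theorem A

We use the following known facts. Consider the Shimura variety of a quaternion algebra over a totally real field, split at a nonempty set $\Sigma$ of real places. In the noncompact case, use the intersection cohomology of the Baily–Borel compactification. Coefficients are constant.

**(Q1)** (Langlands, Brylinski–Labesse, Reimann; see [BL, Re, Ne].) A parallel weight two cuspidal representation $\Pi$ contributes if its Jacquet–Langlands transfer exists and has vectors of the given level. It contributes in degree $|\Sigma|$. On an open subgroup of the Galois group, this contribution has as semisimplification a nonzero multiple of $\bigotimes_{\tau\in\Sigma}{}^\tau\rho_{\Pi,\ell}$. Here ${}^\tau\rho$ denotes the conjugate of $\rho$ by an extension of $\tau$ to $\overline{\mathbb Q}$. On an open subgroup, all remaining constituents are powers of the cyclotomic character.

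**(Q2)** (Nekovář [Ne].) This cohomology is a semisimple representation of the global Galois group.

We need (Q2) only for Corollary C.

Write $\rho=\rho_{\pi,\ell}$, and suppose for a contradiction that $j(\rho|_{\mathrm{Gal}_{F_v}})=2$.

**Step 1: reductions.** The Zariski closure of the image of $\rho$ is reductive. If its identity component were a torus, $\rho$ would be a sum of characters on an open subgroup, and $j$ would be $1$. So the closure contains $\mathrm{SL}_2$. Therefore $\rho$ and $\mathrm{Sym}^2\rho$ are irreducible on every open subgroup, and quadratic base changes of $\pi$ remain cuspidal. After a real quadratic base change if necessary, we may assume $d\ge2$.

Let $(r,N)$ be the Weil–Deligne representation at $v$. A power of $r(\Phi)$ is central in the image of $r$, so the nontrivial unipotent part of $r(\Phi)$ commutes with that image. It follows that $r^{\mathrm{ss}}=\chi\oplus\chi$ for a character $\chi$. Also $N=0$, because the Frobenius eigenvalues are equal.

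By local–global compatibility up to Frobenius semisimplification, $\pi_v$ is a twist of an unramified representation. Twisting by a finite order Hecke character does not change $j$. So we may assume that $\pi_v$ is unramified.

**Step 2: realizing the symmetric square.** Choose $K$ and $B$ as in §3.1. The base change $\Pi$ of $\pi$ to $K$ transfers to $B^\times$, since $B$ is ramified only at real places. Choose a small level $U_B$ at which the transfer has fixed vectors, with $U_{B,w}\cong\mathrm{GL}_2(O')$. Let $X_B$ be the resulting smooth compact Shimura surface.

Both $\tau_1$ and $\tau_2$ extend to elements of $\mathrm{Gal}_F$. So both conjugates of $\rho_{\Pi,\ell}=\rho|_{\mathrm{Gal}_K}$ in (Q1) are isomorphic to $\rho|_{\mathrm{Gal}_K}$. Hence, on an open subgroup of $\mathrm{Gal}_F$, the irreducible representation $\mathrm{Sym}^2\rho$ is a subquotient of $H^2(X_0)$ for some geometric component $X_0$ of $X_B$.

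**Step 3: passing to $M$.** By real approximation, $B^\times$ permutes the components of $(\mathbb C\smallsetminus\mathbb R)^2$ transitively. So $X_0(\mathbb C)=\Gamma_0\backslash\mathcal D$, where $\Gamma_0$ is the stabilizer of $\mathcal D$ in $B^\times\cap gU_Bg^{-1}$ for some finite adelic $g$.

Under $B_w^\times\cong\mathrm{GL}(W_w)$, the maximal compact subgroup $g_wU_{B,w}g_w^{-1}$ is the stabilizer of a lattice. Take this lattice as $\Lambda_w$. Then choose $n$ large and $U^p$ small, so that $B^1\cap U\subset\Gamma_0$. By (2), we obtain a finite surjective morphism
$$(M_0)_{\mathbb C}\longrightarrow (X_0)_{\mathbb C}.$$
Both varieties are projective and defined over $\overline{\mathbb Q}$. Spreading out and specializing gives such a morphism over $\overline{\mathbb Q}$, hence over a number field. Pullback embeds $H^2(X_0)$ in $H^2(M_{\overline{\mathbb Q}})$, equivariantly for an open subgroup of $\mathrm{Gal}_F$.

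Restrict to the decomposition group defined by $\iota$. By §2 and Theorem 5,
$$3=j(\mathrm{Sym}^2\rho)\le j(H^2(M))\le2 .$$
This contradiction proves Theorem A. ∎

## 6. Proofs of the corollaries

*Proof of Corollary B.* Given Theorem A, we can follow [CE]. Take $\ell=p$. The representation $\rho_{\pi,p}|_{\mathrm{Gal}_{\mathbb Q_p}}$ is crystalline. Its filtered module has dimension two over $\overline{\mathbb Q}_p$, with filtration jumps $0,1$. The eigenvalues of its linear Frobenius are the roots $\alpha,\beta$ of the Hecke polynomial.

If $\alpha=\beta$, Theorem A makes Frobenius a scalar of valuation $1/2$. The line $\mathrm{Fil}^1$ is then Frobenius-stable, with Hodge number $1$ and Newton number $1/2$. This contradicts weak admissibility. So $\alpha\ne\beta$. Since $|\alpha|=|\beta|=\sqrt p$ by [B2], we get $|\alpha+\beta|<2\sqrt p$.

For $U_v$, consider a local representation of conductor exponent $c$ at level exponent $c+e\in\{1,2\}$. By newform theory, $U_v$ is annihilated by $t^{e-1}(t-\alpha)(t-\beta)$ if $c=0$. It is annihilated by $t^e(t-a_v)$ if $c>0$, and $a_v\ne0$ when $c=1$. Each of these polynomials has distinct roots. ∎

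The hypothesis $F_v=\mathbb Q_p$ cannot simply be dropped. The base change of a non-CM elliptic curve with $a_p=0$ to a real quadratic field in which $p$ is inert has equal Satake parameters at $p$.

*Proof of Corollary C.* By (Q1) and (Q2), on an open subgroup the (intersection) cohomology is a direct sum of cyclotomic powers and tensor products of representations ${}^\tau\rho_{\Pi,\ell}$. These are Frobenius-semisimple everywhere by Theorem A. This settles the compact case.

In the Hilbert case, let $X^\circ\subset X$ be the open variety and $X^*$ its Baily–Borel compactification. The kernel $J$ of $H^i(X)\to H^i(X^\circ)$ is the sum of the Gysin images from the boundary components. These components are smooth projective toric varieties, so $J$ is spanned by algebraic classes and is Frobenius-semisimple. By the decomposition theorem, $H^i(X)/J$ is the image of $IH^i(X^*)$ in $H^i(X^\circ)$, so it too is Frobenius-semisimple.

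An ample class and its Lefschetz decomposition define a polarization of $H^i(X)$, which is Galois-equivariant with values in a Tate twist. It is nondegenerate on the Hodge substructure $J$. Hence $J$ has a Galois-stable complement, and the result follows. ∎

## 7. Proof of Theorem D

By [Dr, Proposition 2.17], there is a smooth curve mapping to the variety, with image containing $x$, on which $\sigma$ stays irreducible. So we may assume that the variety is a curve.

If the identity component of the algebraic monodromy group is a torus, all elements of that group are semisimple. Otherwise the group contains $\mathrm{SL}_2$, so $\sigma$ stays irreducible after extending constants. We may then assume that $x$ is rational over the constant field $\mathbb F_q$. After a constant twist, we may also assume that $\det\sigma$ has finite order.

### 7.1. Input from shtukas

Let $C$ be the complete curve. The Langlands correspondence [LL] attaches to $\sigma$ a nonzero cuspidal eigenform $f$ on
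$$Y=\mathrm{Bun}_{2,N}(\mathbb F_q)/\Xi.$$
Here the level $N$ avoids $x$, and $\Xi$ is generated by a central idele of nonzero degree. Give $y\in Y$ the mass $1/|\mathrm{Aut}\,y|$. The total mass is finite. Let $\mathcal A$ be the space of finitely supported $\overline{\mathbb Q}_\ell$-valued functions on $Y$, with the associated bilinear form $(\ ,\ )$. It contains $f$. Let $T_x$ be the Hecke operator summing over the $q+1$ neighbours at $x$.

Let $\mathcal S$ be the geometric fibre over $(x,x)$ of Drinfeld's stack of rank two shtukas
$$\mathcal E\hookrightarrow\mathcal E'\hookleftarrow{}^\tau\mathcal E,$$
with level $N$, modulo $\Xi$. It is a smooth Deligne–Mumford surface. It is an increasing union of open substacks that are quotients of quasi-projective surfaces by finite groups [Va]. Put $H=H^2_c(\mathcal S,\overline{\mathbb Q}_\ell(1))$, with cup product $\langle\ ,\ \rangle$.

We use the following results of V. Lafforgue [VL, §§5, 6, 9, 10], with Xue's smoothness theorem [Xu]. The space $H$ has an action of $\mathrm{Weil}(C\smallsetminus N)^2$. For a Frobenius element $\gamma_x$ at $x$, the pair $(\gamma_x,1)$ acts as the normalized first partial Frobenius $\Phi$. There are creation and annihilation maps $c:\mathcal A\to H$ and $a:H\to\mathcal A$ satisfying
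$$ac=2,\qquad a\Phi c=\pm q^{-1/2}T_x,\qquad a\,(\gamma,1)\,cf=\mathrm{tr}\,\sigma(\gamma)\cdot f.\tag{5}$$
For Frobenius elements $\gamma$, the last identity is the equality of excursion and Hecke operators. It extends to all $\gamma$ by continuity and Chebotarev's theorem.

### 7.2. Two families of complete curves

Let $\mathcal S'$ be the corresponding fibre with the two modifications in the opposite order. Forgetting the middle bundle gives proper birational maps $\mathcal S\to\overline{\mathcal S}\leftarrow\mathcal S'$. The local model of each is the minimal resolution of a quadric cone, namely the Schubert variety of coweight $(1,-1)$. The singular points are the $y\in Y$, where $\mathcal E={}^\tau\mathcal E$. The exceptional curves $P_y\subset\mathcal S$ and $P_y'\subset\mathcal S'$ have the form $[\mathbb P^1/\mathrm{Aut}\,y]$, with normal bundle of degree $-2$ on $\mathbb P^1$.

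The direct image of $\overline{\mathbb Q}_\ell[2](1)$ on $\overline{\mathcal S}$ has a skyscraper summand, corresponding to the trivial summand of $\mathrm{St}\otimes\mathrm{St}^*$. By construction, $c$ and $a$ come from its inclusion and projection. So, up to constants, they are the cycle class map and the degree map for the curves $P_y$. Rescale $c$ and $a$ by reciprocal constants, which preserves (5). Using $ac=2$, we get
$$c(1_y)=[P_y],\qquad\langle ch,\xi\rangle=-(h,a\xi).\tag{6}$$

The partial Frobenius $\mathrm{Fr}_1:\mathcal S\to\mathcal S'$ is finite and radicial of degree $q$. Indeed, the two partial Frobenius maps compose to the total Frobenius, and dualizing bundles exchanges them. By definition,
$$\Phi=\pm q^{-1/2}\,\mathrm{Fr}_1^*\circ b,$$
where $b$ identifies the cohomologies of $\mathcal S$ and $\mathcal S'$. This identification comes from the fact that the two stacks over $(C\smallsetminus N)^2$ are small resolutions of the same stack. It respects Verdier duality and the skyscraper summands. So $b$ is an isometry and $b[P_y]=\pm[P_y']$.

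Therefore $\Phi$ is an isometry, and $\Phi[P_y]=\pm q^{-1/2}[Q_y]$, where $Q_y=\mathrm{Fr}_1^*P_y'$ has complete irreducible support. Write $P(h)=\sum h(y)P_y$ and $Q(h)=\sum h(y)Q_y$. Equations (5) and (6) give
$$P(h)^2=-2(h,h),\qquad Q(h')^2=-2q(h',h'),\qquad P(h)\cdot Q(h')=(h,T_xh').\tag{7}$$
The last sign is positive because $P_y$ and $Q_{y'}$ have distinct supports: $\mathcal E$ is constant on the first and varies on the second.

Let $\mathcal N=c\mathcal A+\Phi c\mathcal A\subset H$ be the span of the classes of all these curves.

**Lemma 6.** *The cup product is nondegenerate on $\mathcal N$.*

*Proof.* Intersection numbers are rational. So it suffices to take a $\mathbb Q$-combination $Z$ of the curves $P_y,Q_y$, orthogonal to all of them, and show that $[Z]=0$. We may assume that $Z$ is supported on one connected component $\mathcal S_0$.

We first find a combination $L$ of these curves on $\mathcal S_0$ with $L^2>0$. Join $P_y$ to $Q_{y'}$ when they meet. Take a connected component of this bipartite graph lying in $\mathcal S_0$, with index sets $Y_1,Y_2\subset Y$. Both $T_x$ and its transpose have degree $q+1$. So $Y_1$ and $Y_2$ have the same finite mass $m>0$, and $(1_{Y_1},T_x1_{Y_2})=(q+1)m$.

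Let $h_i$ be the indicator functions of finite subsets exhausting $Y_i$, and put $L=tP(h_1)+Q(h_2)$. By (7),
$$L^2\longrightarrow m\big(-2t^2+2(q+1)t-2q\big)=2m(t-1)(q-t).$$
For $t=3/2$ the limit is positive. So $L^2>0$ for large enough finite subsets.

Choose a connected open substack $\mathcal S_1\subset\mathcal S_0$ containing the supports of $Z$ and $L$, with a connected finite étale cover $V\to\mathcal S_1$ by a quasi-projective surface. Let $\overline V$ be a smooth projective compactification. The pullbacks of $Z$ and $L$ are divisors on $\overline V$ with
$$L^2>0,\qquad Z\cdot L=Z^2=0.$$
By the Hodge index theorem, $Z$ is numerically trivial on $\overline V$. By Matsusaka's theorem, its class in $H^2(\overline V)(1)$ is zero.

The kernel of $H_c^2(V)(1)\to H^2(\overline V)(1)$ is a quotient of $H^1(\overline V\smallsetminus V)(1)$, which has negative weights. The class of $Z$ is fixed by a power of Frobenius, so it vanishes in $H^2_c(V)(1)$. Pullback from $H^2_c(\mathcal S_1)(1)$ is injective. Hence the class vanishes there, and so also in $H$. ∎

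### 7.3. Conclusion

If $\sigma(\gamma_x)$ has distinct eigenvalues, it is semisimple. Suppose it has a repeated eigenvalue $\alpha$, and put
$$\xi=(\Phi-\alpha)cf\in\mathcal N.$$
By (5),
$$a\xi=(2\alpha-2\alpha)f=0,\qquad a\Phi^{-1}\xi=(2-\alpha\cdot2\alpha^{-1})f=0.$$
Since $\Phi$ is an isometry, (6) shows that $\xi$ is orthogonal to both $c\mathcal A$ and $\Phi c\mathcal A$. Lemma 6 gives $\xi=0$. Applying $a\circ(\gamma,1)$ and using (5), we obtain
$$\mathrm{tr}\big(\sigma(\gamma)(\sigma(\gamma_x)-\alpha)\big)=0\qquad\text{for every }\gamma.$$
By irreducibility, the matrices $\sigma(\gamma)$ span $M_2(\overline{\mathbb Q}_\ell)$. Hence $\sigma(\gamma_x)$ is the scalar $\alpha$. ∎
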